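\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\sR}{\mathsf R}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title{Strong KPZ universality for the\\ Hairer--Quastel model in equilibrium}
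\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the stationary Hairer--Quastel model converges to the KPZ fixed point at every fixed strength of the asymmetry, for every Lipschitz nonlinearity with nonzero second Hermite coefficient. The proof uses no monotonicity of the model. It also shows that a class of systems with several conservation laws decouples into independent KPZ fixed points.
\end{abstract}

\section{Introduction}

Let $H$ solve
\begin{equation}\label{eq:model}
 \partial_t H=\tfrac12\Delta H+\eps^{1/2}\rho*F(\rho*\partial_xH)+\xi
\end{equation}
on $[0,\infty)\times\R$, where $\xi$ is a space-time white noise, $\rho$ is a mollifier, and $H(0,\cdot)$ is an independent two-sided Brownian motion. This is the stationary form, due to Gubinelli and Perkowski~\cite{GP16}, of the growth model of Hairer and Quastel~\cite{HQ}; the unknown in \cite[Remark~3]{GP16} is a rescaling of $\rho*\partial_xH$. Both papers prove \emph{weak} universality: as $\eps\to0$, the model is described on the time scale $\eps^{-2}$ by the KPZ equation. See \cite{HX,KWX,Yang} for extensions. The \emph{strong} universality conjecture says that no tuning is needed: for fixed $\eps$ the large scale limit should be the KPZ fixed point of~\cite{MQR}. We prove this conjecture for~\eqref{eq:model}.

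We assume that $\rho$ is even, that $\int\rho=1$, that $\hat\rho$ has compact support, and that $|\rho(x)|+|\rho'(x)|\lesssim\exp(-|x|^{2\gamma})$ for some $\gamma\in(0,1/2)$. Let $U$ be a centered Gaussian variable with variance $\int\rho^2$, and define $c_0,c_1,c_2$ by
\[ \E[F(z+U)]=c_0+c_1z+c_2z^2+O(|z|^3). \]
We write $\mathfrak h$ for the KPZ fixed point, normalized as in~\cite{MQR} and started from a two-sided Brownian motion of variance $2$.

\begin{theorem}\label{thm:main}
Let $F$ be Lipschitz with $c_2\ne0$, let $\eps>0$ be arbitrary, and set $\beta=2\eps^{1/2}c_2$. As $n\to\infty$, the finite dimensional distributions in $(t,x)\in[0,\infty)\times\R$ of
\[ H^n(t,x)=n^{-1/2}\Big[H\big(n^{3/2}t,\;nx-\eps^{1/2}c_1n^{3/2}t\big)-\eps^{1/2}c_0n^{3/2}t\Big] \]
converge to those of $2^{-1/2}\operatorname{sgn}(\beta)\,\mathfrak h(\sqrt2|\beta|t,x)$.
\end{theorem}

In particular, along the characteristic the fluctuations have order $t^{1/3}$ and follow the Baik--Rains law. The function $F$ need not be convex, even or smooth, and no comparison principle is assumed for~\eqref{eq:model}. This allows us to treat systems.

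\begin{theorem}\label{thm:systems}
Consider~\eqref{eq:model} with values in $\R^d$, where $\xi$, $H(0,\cdot)$ and $U$ have independent components. Let $F:\R^d\to\R^d$ be a Lipschitz gradient field such that
\[ \E[F_\alpha(z+U)]=c_0^\alpha+c_1^\alpha z_\alpha+c_2^\alpha z_\alpha^2+O(|z|^3),\qquad c_2^\alpha\neq0,\qquad \alpha=1,\dots,d. \]
Then for every $\eps>0$ the components of $H$, each rescaled with its own constants, converge jointly to the limits in Theorem~\ref{thm:main}, and these limits are independent.
\end{theorem}

An example is $F=\nabla(\sin z_1+\sin z_2+J\cos z_1\cos z_2)$, for any $J\in\R$.

Both results come from a comparison with the stochastic Burgers equation. On the torus of length $N$, let $L$ be the generator of $\partial_xH(t,x-\eps^{1/2}c_1t)$, and let $L_0$ be that of $\partial_tu=\frac12\Delta u+\frac\beta2\partial_xu^2+\partial_x\xi$. Both processes leave the law $\mu$ of white noise invariant.

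\begin{theorem}\label{thm:resolvent}
Under the assumptions of Theorem~\ref{thm:main}, for every $C>1$,
\[ \lambda\big\|(\lambda-L)^{-1}\psi-(\lambda-L_0)^{-1}\psi\big\|_{L^2(\mu)}\longrightarrow0\qquad(N\to\infty), \]
uniformly over $N^{-C}\le\lambda\le N^{-1/C}$ and over all $\psi$ with $\|\psi\|_{L^2(\mu)}\le1$ and $\|\psi\|_\infty\le N^C$.
\end{theorem}

Convergence to the fixed point is known for a number of integrable models, see for instance \cite{MQR,ACH}, and in particular for the KPZ equation \cite{QS,Vir,Wu}. We use the last result as an input. The closest work to ours is that of Quastel and Sarkar~\cite{QS}. They compare the semigroups of two processes with the same invariant measure through Dirichlet forms, and exploit the role of the maximizer of the height; see also the resolvent comparison of Quastel and Valk\'o~\cite{QV}. For the exclusion processes considered there the flux is exactly quadratic, and the difference of the generators satisfies a sector condition. For general $F$ no such condition is available.

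Our argument has three steps. First, the gradient of a slowly evolving observable of the Burgers equation lives on the sparse set where the height looks like a peak on many scales. For the time reversed equation it lives on valleys. Sparsity replaces the sector condition, and shows that a certain measure $\eta$ of the large scale discrepancy between $L$ and $L_0$ is small for small $\eps$. Second, a local perturbation cannot connect peaks with valleys in a short time. Together with a resolvent identity this gives $\eta\le5\eta^2$, hence $\eta=0$. Third, analyticity in the viscosity removes the restriction on $\eps$.

Some tools are borrowed. Writing a divergence free drift through a stream matrix and continuing analytically in the viscosity are classical in homogenization \cite{KT,AM}. Bounding increments by two stationary solutions, and using their independence on opposite half-lines, is a technique from last passage percolation~\cite{BBS}.

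\begin{remark}
As in~\cite{GP16}, we need the explicit invariant measure, and so the second mollification in~\eqref{eq:model}. The decay of $\rho$ excludes the sharp Fourier cutoff. Theorem~\ref{thm:systems} proves the decoupling hypothesis of nonlinear fluctuating hydrodynamics~\cite{SS} only when the quadratic couplings between different modes vanish; the higher order couplings are arbitrary. For decoupling under weak asymmetry see~\cite{CGMO}.
\end{remark}

\paragraph{Notation} We set $\T=\R/N\mathbb Z$ and regard functions on $\T$ as periodic functions on $\R$. The white noise $u\sim\mu$ includes its zero mode, and $h$ denotes a primitive of $u$ on $\R$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of both $L^2(\mu)$ and $L^2(\mathrm dx\otimes\mu)$. A quantity is $O(R^{-\infty})$ if it is $O(R^{-m})$ for every $m$, and it is \emph{negligible} if it is $O(N^{-\infty})$. Sums over $r$ run over dyadic numbers. The kernel of $e^{t\Delta/2}$ on $\R$ is $q_t$.

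\section{Preliminaries}

\paragraph{Speed of propagation} The difference of two solutions of~\eqref{eq:model}, in any moving frame, solves a linear equation
\[ \partial_t\delta=\mathcal L_t\delta:=\tfrac12\Delta\delta+c\,\partial_x\delta+\rho*(m_t\,\rho'*\delta) \]
with a bounded coefficient $m_t$. Let $w(y)=\exp(\pm(1+\operatorname{dist}(x,y))^\gamma)$. Then $|w'|\le w$, and convolution with $\rho$ or $\rho'$ is bounded on $L^2(w^2)$. Hence
\begin{equation}\label{eq:speed}
 \|w\delta_t\|_{L^2}^2+\int_0^t\|w\partial_x\delta_s\|_{L^2}^2\dd s\lesssim e^{Ct}\|w\delta_0\|_{L^2}^2 .
\end{equation}
After subtracting the solution of the linear equation, the same estimate with the decaying weight gives existence and uniqueness for~\eqref{eq:model} on $\R$. It also shows that periodizing the noise and the initial slope changes the solution by a negligible amount for $|x|\le N^{1/2}$ and $t\le N^{\gamma/2}$. We therefore work on $\T$.

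\paragraph{Scaling and Galilean transformation} After changing the sign of $H$ and moving a constant from $F$ to $\eps$, we may assume $c_2=1/2$. Until Section~\ref{sec:invariance} we take $\eps\le1$ and use the weakly asymmetric variables $\eps^{1/2}H(t/\eps^2,x/\eps)$ in the moving frame. The model becomes
\begin{equation}\label{eq:rescaled}
 \partial_th=\tfrac12\Delta h+\rho_\eps*F_\eps(\rho_\eps*u)-c_1\eps^{-1/2}u+\xi,\qquad u=\partial_xh,
\end{equation}
with $\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$ and $F_\eps(z)=\eps^{-1}F(\eps^{1/2}z)$. The Burgers equation now has $\beta=1$. Since $\eps$ is fixed, this only multiplies $N$ and $\lambda$ by constants.

\paragraph{Generators} A cylinder function is a $C_b^\infty$ function of finitely many Fourier coefficients of $u$. If $\mathrm D$ is the Malliavin derivative, then $\nabla_xg=-\partial_x\mathrm D_xg$ is the derivative of $g$ with respect to the height at $x$. We write $\mathcal H^1$ for the domain of the closure of $\nabla$. The Ornstein--Uhlenbeck generator is $S=-\frac12\nabla^*\nabla$.

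On any sufficiently large finite set of Fourier modes, the slope in~\eqref{eq:rescaled} solves a closed SDE with Lipschitz drift. The nonlinear part of the drift is divergence free for $\mu$, by the computation in \cite[Lemma~5]{GP16}. Thus $L=S+A$ and $L^*=S-A$, the cylinder functions are a core for both, and $\langle v,-Lv\rangle=\frac12\|\nabla v\|^2$ on $\dom L$. We write $P_t$, $\cR_\lambda$ for the semigroup and resolvent of $L$, and $P^0_t$, $\cR^0_\lambda$ for those of $L_0$.

The stationary Burgers equation is the limit of its Galerkin approximations, it is given by the Cole--Hopf formula, and its time reversal has the law of $-u$ \cite{GJ,GP18,GP20}. For cylinder $v$, the Galerkin drifts applied to $v$ converge in the dual of $\mathcal H^1$ to a limit $A_0v$. Passing to the limit in the resolvent equation gives, for $g\in\dom L_0$,
\begin{equation}\label{eq:weak}
 \tfrac12\|\nabla g\|^2\le\langle g,-L_0g\rangle,\qquad \langle v,L_0g\rangle=\langle(S-A_0)v,g\rangle .
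\end{equation}
Every statement about $L_0$ has a counterpart for $L_0^*$, obtained from $u\mapsto-u$.

\paragraph{The Cole--Hopf representation} Let $Z(x,y)$, $x,y\in\R$, be the Green function of the multiplicative stochastic heat equation from $(0,x)$ to $(T,y)$, with $N$-periodic noise. Let $\tilde Z$ be the Green function for a white noise on $\R$ which agrees with it on $[-N/2,N/2]$. We use the following facts.
\begin{itemize}
\item[(Z1)] The ratio $Z(x',y)/Z(x,y)$ increases in $y$ if $x<x'$, and likewise for $\tilde Z$. The law of $\tilde Z(x,y)/q_T(x-y)$ is invariant under translations of $\R^2$ and under exchanging $x$ and $y$. See~\cite{AJRS}.
\item[(Z2)] The variable $Z(x,y)/q_T(x-y)$ has mean one, and its moment of order $m\in\R$ is at most $e^{C_m(1+T)}$, uniformly in $x,y$ and $N\ge1$; likewise for $\tilde Z$. For $T\le1$ these are the standard positive and negative moment bounds, see~\cite{HL}. Larger $T$ follow from the Chapman--Kolmogorov equation and Jensen's inequality. Moreover, $\E\sup_{|x|,|y|\le N/4}|Z-\tilde Z|\lesssim e^{-N}$ for $1\le T\le N^{1/50}$. Indeed, the two chaos expansions differ only through paths that leave $[-N/2,N/2]$, which have weight $e^{-cN^2/T}$.
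\item[(Z3)] Uniformly in large $T$ and $s\geq1$, by \cite{CG1,CG2,CGH},
\[ \P\Big(\sup_{|y|\le T^{2/3}}\big|\log\tilde Z(0,y)+y^2/2T+T/24\big|>sT^{1/3}\Big)\lesssim e^{-cs}. \]
\item[(Z4)] For $\theta>0$ let $B^-$ and $Y$ be independent two-sided Brownian motions with drifts $-\theta$ and $\theta$. Set $B^+(y)=B^-(y)+\log\int_{-\infty}^ye^{Y-B^-}-\log\int_{-\infty}^0e^{Y-B^-}$. Then $B^+$ is a Brownian motion with drift $\theta$, and the pair $(B^-,B^+)$ is jointly invariant, modulo constants, for the KPZ equation on $\R$~\cite{GRSS}. Note that $B^+-B^-$ increases, and that $B^+|_{(-\infty,0]}$ is independent of $B^-|_{[0,\infty)}$.
\end{itemize}
The Burgers height is $h_T(y)=\log\int e^{h(x)}Z(x,y)\dd x$. We define
\[ K(y,x)=e^{h(x)-h_T(y)}Z(x,y),\qquad Q_TV(x,u)=\E\Big[\int_\R K(y,x)V(y,u_T)\dd y\,\Big|\,u_0=u\Big]. \]
Since $\int K(y,x)\dd x=1$, the operator $Q_T$ preserves integrals with respect to $\mathrm dx\otimes\mu$. If $V$ is supported in a set $\cS$, then $|Q_TV|^2\le Q_T\one_\cS\cdot Q_T|V|^2$. So for every set $\mathcal E$ of pairs $(x,u)$,
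\begin{equation}\label{eq:CS}
 \|\one_{\mathcal E}Q_TV\|^2\le\sup_{\mathcal E}\,(Q_T\one_\cS)\;\|V\|^2 .
\end{equation}
Jensen's inequality and (Z2) give the crude bound
\begin{equation}\label{eq:crude}
 \E[K(y,x)^2\mid u_0=u]^{1/2}\lesssim e^{CT}q_T(x-y)\int q_T(y-z)e^{h(x)-h(z)}\dd z .
\end{equation}

\begin{lemma}\label{lem:Q}
For $g\in\dom L_0$ we have $\nabla P^0_Tg=Q_T\nabla g$. For bounded $\psi$,
\[ \|\nabla P^0_s\psi\|_{L^4(\mu;L^2(\T))}\lesssim N(s\wedge1)^{-1/2}\|\psi\|_\infty . \]
\end{lemma}

\begin{proof}
For cylinder $g$ the first claim is the chain rule. It extends by approximation in $\mathcal H^1$, since $Q_T$ is a contraction of $L^1$. For the second claim we may take $s\le1$. Let $Z_t$ and $Y_t$ solve the stochastic heat equation from $e^h$ and $\varphi e^h$, with $\varphi$ smooth and periodic. For small $\tau$, the process $Z_t+\tau(1-t/s)Y_t$ solves the same equation with a bounded adapted shift of the noise, and equals $Z_s$ at time $s$. Differentiating Girsanov's formula at $\tau=0$, we get
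\[ \Big|\int_\T\varphi\,\nabla P_s^0\psi\Big|^2\le\frac{\|\psi\|_\infty^2}{s^2}\int_0^s\E\Big[\int_\T(Y_t/Z_t)^2\,\Big|\,u_0\Big]\dd t\le\frac{\|\psi\|^2_\infty}{s^2}\int_0^s\!\int_\T\varphi^2\,Q_t1\dd t. \]
By~\eqref{eq:crude}, the second moment of $\sup_xQ_t1(x,u)$ is $O(N)$ for $t\le1$.
\end{proof}

From now on all objects depend on $N$, and estimates are claimed for large $N$.

\begin{definition}
A rate $\lambda$ is \emph{admissible} if $N^{-C}\le\lambda\le N^{-\delta}$ for some $C$ and $\delta\in(0,1)$. A function $g\in\dom L_0$ is \emph{tame} if $\|g\|_\infty+\|L_0g\|_\infty\le N^C$ for some $C$. It is \emph{$\lambda$-slow} if in addition
\[ \tn g_\lambda^2:=\langle g,-L_0g\rangle+\lambda^{-1}\|L_0g\|^2\le1 . \]
With $L_0^*$ in place of $L_0$ we speak of tame$^*$ and $\lambda$-slow$^*$ functions, and write $\tn{\cdot}^*_\lambda$.
\end{definition}

By Lemma~\ref{lem:Q} and the formula $g=\cR^0_1(1-L_0)g$, the gradient of a tame function is polynomially bounded in $L^4(\mu;L^2)$. So \emph{events of negligible probability carry a negligible part of $\|\nabla g\|^2$}, which we use without further comment. If $g$ is $\lambda$-slow, then $e=g-P^0_Tg$ satisfies $\langle e,-L_0e\rangle\le\|e\|\|L_0e\|\le2T\lambda$. Therefore
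\begin{equation}\label{eq:far}
 \|\nabla g-Q_T\nabla g\|\le2(T\lambda)^{1/2}.
\end{equation}

\section{Boltzmann--Gibbs principle}

We show that $A-A_0$ is small when it acts on slow functions, uniformly in the time scale.

\subsection{A formula for the drift}

Let $k_r(x)=r^{-1}(1+|x|/r)^{-3}$ and $X_r(x)=r^{-1/2}\int k_r(y)|h(x+y)-h(x)|\dd y$. For $r\le N$ the variable $X_r(x)$ has Gaussian tails, uniformly in $r$.

\begin{lemma}\label{lem:stream}
The form $\cB(v,g)=\langle v,(A-A_0)g\rangle$ satisfies, uniformly in $\eps\le1\le N$,
\begin{equation}\label{eq:stream}
 |\cB(v,g)|\lesssim\sum_{r\le N}(r\wedge\eps)^{1/2}\,\E\int_\T(1+X_r^2)\,(k_r*|\nabla v|)\,(k_r*|\nabla g|)\dd x .
\end{equation}
It extends to all $v,g\in\mathcal H^1$ for which the right hand side is finite.
\end{lemma}

\begin{proof}
Consider a drift $\vartheta*G(\vartheta*u)$ for the height, with $\vartheta$ even. Let $\vartheta_s=e^{s\Delta}\vartheta$, $u^s=\vartheta_s*u$, $\sigma_s^2=\E[u^s(x)^2]$ and $V^g_s=\vartheta_s*\nabla g$. Let $G_s$ be the convolution of $G$ with the centered Gaussian law of variance $\sigma_0^2-\sigma_s^2$. For cylinder $v,g$ put $I(s)=\E\int_\T v\,G_s(u^s)V_s^g$. Then $I(0)$ is the form associated with the drift, and $I(\infty)=0$ because $\int_\T\nabla g=0$.

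We have $\partial_s[G_s(u^s)]=G_s'(u^s)\Delta u^s-G_s''(u^s)\E[u^s\Delta u^s]$, and $\partial_xu^s(x)$ is independent of $u^s(x)$. Gaussian integration by parts gives
\[ \E\big[\Phi\,\partial_s[G_s(u^s)]\big]=-\E[G_s'(u^s)\partial_xV^\Phi_s],\qquad \E\big[\Phi\,\partial_x[G_s(u^s)]\big]=-\E[G_s'(u^s)V_s^\Phi]. \]
To compute $I'(s)$, use the first identity with $\Phi=vV^g_s(x)$. In the term containing $\partial_sV_s^g=\Delta V^g_s$, integrate by parts in $x$ and use the second identity with $\Phi=v\,\partial_xV_s^g(x)$. The second derivatives of $g$ cancel, by symmetry of the Hessian. Hence
\begin{equation}\label{eq:heat}
 I(0)=\int_0^\infty\E\int_\T G_s'(u^s)\big(\partial_xV^v_s\,V_s^g-V^v_s\,\partial_xV_s^g\big)\dd x\dd s .
\end{equation}

The form $\cB$ is the difference of two such expressions. In the first, $\vartheta=\rho_\eps$ and $G=F_\eps$. In the second, $\vartheta$ is the Dirac mass and $G_s'(z)=c_1\eps^{-1/2}+z$. Put $r=\sqrt s$.

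For $r\le\eps$ we bound them separately. The first contributes at most a constant times the term $r\simeq\eps$ of~\eqref{eq:stream}, since $|G_s'|\lesssim\eps^{-1/2}$. In the second, $|G_s'(u^s)|\lesssim r^{-1/2}(1+X_r)$, the derivative costs $r^{-1}$, and a dyadic range of $s$ has length of order $r^2$. This gives the factor $r^{1/2}$.

For $\eps\le r\le N$ we have $\sigma_s^2\lesssim1/r$ and $|u^s|\lesssim r^{-1/2}X_r$. Expand $(\tau,w)\mapsto\E[F'(w+\tau U)]$ around $(1,0)$. As $F'$ is bounded and $c_2=1/2$, in the first expression
\[ G_s'(u^s)=c_1\eps^{-1/2}+u^s+O\big(\eps^{1/2}r^{-1}(1+X_r^2)\big). \]
Since $\rho$ is even with integral one, the $j$-th derivatives of the two kernels $\vartheta_s$ differ by $O((\eps/r)^2r^{-j}k_r)$. So each dyadic range contributes the factor $\eps^{1/2}(1+X_r^2)$. For $s>N^2$ the bounds with $r=N$ hold with an additional factor $e^{-cs/N^2}$, because gradients have mean zero.
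\end{proof}

\subsection{Peaks}

We use an absolute constant $b\in(0,1)$, determined by the next lemma, and we set $\kappa=10^{-5}b$. For $R\ge1$ let $a_R=R^{3\kappa}$ and $\theta_R=a_R^2R^{-1/2}$. With a two-sided Brownian motion $B$, define
\[ p_R(\varphi,a)=\P\big(\varphi(y)+B(y)-\theta_R|y|\le a\text{ for all }|y|\le R\big),\qquad p_R(\varphi)=p_R(\varphi,a_R). \]
We apply this to the \emph{profile} $h^x=h(x+\cdot)-h(x)$. The formula for the maximum of a Brownian motion with drift gives
\begin{equation}\label{eq:ballot}
 p_R(0,3a_R)+\E[p_R(W,3a_R)]\lesssim(a_R\theta_R)^2=a_R^6/R,
\end{equation}
where $W$ is another Brownian motion. Typical values are much smaller than this mean.

\begin{lemma}\label{lem:typical}
If $b$ is small enough, then $\P\big(p_R(W,3a_R)\ge R^{-1-b}\big)\lesssim R^{-b}$.
\end{lemma}

\begin{proof}
Let $m(\varphi)=\int_{R^{1/4}}^{R^{3/4}}\varphi(y)y^{-3/2}\dd y$, and let $\varphi_\pm$ be the positive and negative parts of $\varphi$. Both $m(\varphi)$ and $m(\varphi_-)$ are Lipschitz in the Cameron--Martin norm, with constant $O(\sqrt{\log R})$. The processes $Y=W+B$ and $Y'=W-B$ are independent, and $\E[m(Y_-)]=4\tau\log R$ for an absolute $\tau>0$. By Gaussian concentration, the events
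\[ \mathcal E_1=\{m(Y_-)<3\tau\log R\},\quad \mathcal E_2=\{m(Y')>\tau\log R\},\quad \mathcal E_3=\{m(W)<-\tfrac\tau2\log R\} \]
have probability $O(R^{-c})$, with an absolute $c\in(0,1)$.

Let $\mathcal C=\{Y-\theta_R|\cdot|\le3a_R\text{ on }[-R,R]\}$. For large $R$ we have $m(Y_+)\le1$ on $\mathcal C$, so $\mathcal C\subset\mathcal E_1\cup\mathcal E_2\cup\mathcal E_3$. The event $\mathcal C$ is decreasing in $Y$, while $\mathcal E_1$ is increasing and $\mathcal E_2$ is independent of $Y$. By Harris' inequality and~\eqref{eq:ballot},
\[ \E[p_R(W,3a_R)\one_{\mathcal E_3^c}]\le\P(\mathcal C)\big(\P(\mathcal E_1)+\P(\mathcal E_2)\big)\lesssim R^{-1+18\kappa-c}. \]
Markov's inequality gives the claim with $b=c/3$.
\end{proof}

Let $\cS_R(h)=\{x:p_R(h^x)\ge R^{-1-b}\}$. We say that the dyadic scale $R\geq2$ is \emph{good} at $x$ if
\begin{itemize}
\item[i)] $|h(y)-h(y')|\le R^\kappa(|y-y'|+1/R)^{1/2}$ for all $y,y'\in[x-R,x+R]$ with $|y-y'|\le N$;
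\item[ii)] in case $R\le N^{1/2}$, both sets $\cS_{R^{1/4}}(\pm h)\cap[x-R,x+R]$ have measure at most $R^{1-b/8}$.
\end{itemize}
Let $\sR(x,u)$ be the smallest dyadic scale from which on all scales are good at $x$. Under $\mu$, scale $R$ is good throughout a unit interval with probability $1-O(R^{-\infty})$. For ii) this follows from Lemma~\ref{lem:typical} and Hoeffding's inequality, because $\cS_{R^{1/4}}$ has range of dependence $2R^{1/4}$. It remains true if the tolerance $a_{R^{1/4}}$ is tripled and the bounds in i) and ii) are halved.

We call $h$ \emph{$R$-regular at $x$} if
\begin{equation}\label{eq:regular}
 |h(y)-h(y')|\le8\big(R\vee|y-x|\vee|y'-x|\vee|y-y'|^{-1}\big)^\kappa|y-y'|^{1/2},\qquad|y-y'|\le N.
\end{equation}
If $\sR(x,u)\le R$, then $h$ is $R$-regular at $x$, and $R^3$-regular at all points within distance $R^2$ of $x$.

\begin{lemma}\label{lem:polymer}
Let $R\le N^{1/100}$ be large, let $T=R^{3/2}$, and start the Burgers equation from a height that is $R^3$-regular at $0$.
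\begin{itemize}
\item[i)] If a random set $\cS$ satisfies $|\cS\cap[-a_RR,a_RR]|\le M$ for a constant $M$, then
\[ \E\int_\cS K(y,0)\dd y\lesssim M a_R^6\,p_R(h^0)+O(R^{-\infty}). \]
\item[ii)] There is a pair $B^\pm$ as in (Z4), with $\theta=\theta_R$, such that the following holds with probability $1-O(R^{-\infty})$. Every increment of $h_T$ over a subinterval of $[-2a_RR,2a_RR]$ lies, up to an error $2/R$, between those of $B^-$ and $B^+$.
\item[iii)] With probability $1-O(R^{-\infty})$, all scales $r\in[R^{1/8},R^{1/4}]$ are good for $h_T$ at all $|x|\le a_RR$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a\in\{a_R,R^2\}$ and $\theta=a^2R^{-1/2}$. We construct an event $\mathcal E_a$ of probability $1-O(R^Ce^{-ca})$ on which the estimates below hold.

By the monotonicity in (Z1), the values of $\log\tilde Z$ in a square of side $R$ are controlled by its values on the boundary. So (Z3), stationarity and a union bound give
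\[ \big|\log\tilde Z(x,y)+(x-y)^2/2T+T/24\big|\le aR^{1/2},\qquad|x|,|y|\le R^{20}. \]
By (Z2) we also have $|Z/\tilde Z-1|\le e^{-R}$ in this square. A displacement of order $sR$ with $s\ge a$ costs order $s^2R^{1/2}$ in the parabola, while it gains $O(as^{2/3}R^{1/2})$ from $h$. Consequently:
\begin{itemize}
\item[(a)] $K(y,0)\le e^{-\sqrt R}$ for $aR\le|y|\le R^{10}$;
\item[(b)] for $|y|\le2aR$, the mass of $K(y,\cdot)$ outside $[-4aR,4aR]$ is at most $e^{-\sqrt R}$.
\end{itemize}
In (b) it is enough, by (Z1), to consider $y=\pm2aR$, and the region $|x|>R^{20}$ is removed using $\E Z=q_T$ and Markov's inequality.

Take a pair $W^\pm$ as in (Z4), independent of the noise, and set $B^\pm(x)=\log\int\tilde Z(x,y)e^{W^\pm(y)}\dd y$. Modulo constants this is again such a pair. The integrand is centered at $y=x\pm a^2R$. So for $|x|\le4aR$ the argument for (b) shows that all but a fraction $e^{-\sqrt R}$ of the integral comes from $\pm y>4aR$. By (Z1), for $x<x'$ and $y$ in $[-4aR,4aR]$,
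\begin{equation}\label{eq:sandwich}
 B^-(x')-B^-(x)-\frac1R\le\log\frac{Z(x',y)}{Z(x,y)}\le B^+(x')-B^+(x)+\frac1R .
\end{equation}
The same holds, with another pair, when the two variables of $Z$ are exchanged. Together with (b) this proves ii).

Write $B(x)-\theta|x|$ for $B^-(x)-B^-(0)$ if $x\ge0$, and for $B^+(x)-B^+(0)$ if $x\le0$. By (Z4), $B$ is a two-sided Brownian motion. Let $\Phi=h^0+B-\theta|\cdot|$. We may assume that $|\Phi(x)-\Phi(x')|\lesssim a^2|x-x'|^{1/3}$ for $x,x'\in[-R,R]$ with $|x-x'|\le1$. Then~\eqref{eq:sandwich} gives
\[ K(y,0)\lesssim\Big(\int_{-R}^Re^{\Phi}\Big)^{-1}\lesssim a^6\exp\big(-\max_{[-R,R]}\Phi\big),\qquad|y|\le aR. \]
With (a), this yields the bound in i) for the contribution of $\mathcal E_{a_R}$ and $|y|\le R^{10}$. On $\mathcal E_{R^2}\setminus\mathcal E_{a_R}$ the integral over $|y|\le R^{10}$ is $O(R^9)$ and the probability is $O(R^{-\infty})$. By~\eqref{eq:crude}, the full integral has $L^2$ norm at most $e^{CT}$, so the complement of $\mathcal E_{R^2}$ contributes $O(R^{-\infty})$. So does the region $|y|>R^{10}$, again by~\eqref{eq:crude}. This proves i).

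For iii), the first condition for a good scale follows from ii) and the Brownian modulus of continuity, since $\theta_Rr\le1$. For the second, note that by ii) the function $h_T-B^-$ is within $2/R$ of an increasing function, which grows by $O(r^{1/2+\kappa})$ on $[x-2r,x+2r]$. So outside a set of $y$ of measure $O(r^{3/4+\kappa})$, the profile $h_T^y$ is within distance $2$ of a Brownian profile on $[-r^{1/4},r^{1/4}]$. Now use the estimate under $\mu$, with tripled tolerance, and a union bound over $x$.
\end{proof}

\subsection{The gradient of a slow function}

Given an admissible $\lambda\le N^{-\delta}$, let $R_*$ be the largest dyadic number below $N^{\delta/10^4}$, and let $a_*=a_{R_*}$. A function $\varphi\in C[-R_*,R_*]$ is a \emph{peak} if $p_{R_*}(\varphi)\ge R_*^{-1+b/100}$. Let $D(x,u)$ be the uniform distance from $h^x$ to the set of peaks. We also set $\mathsf n_r(g)=\|(1+X_r^2)\,k_r*|\nabla g|\|$.

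\begin{proposition}\label{prop:gradient}
Let $g$ be $\lambda$-slow and let $f$ be $\lambda$-slow$^*$. For large $N$, with absolute implicit constants,
\begin{equation}\label{eq:nr}
 \mathsf n_r(g)+\mathsf n_r(f)\lesssim\begin{cases}r^{-2\kappa},&r\le1,\\(r\wedge R_*)^{-b/20},&1\le r\le N,\end{cases}
\end{equation}
and
\begin{equation}\label{eq:separated}
 \|\one_{D>0}\nabla g\|+\|\one_{D\le a_*}\nabla f\|\lesssim R_*^{-b/300}.
\end{equation}
\end{proposition}

\begin{proof}
Let $V=\nabla g$, so that $\|V\|^2\le2$.

\emph{Step 1: $V$ lives at regular points.} Let $e(r)=\|\one_{\sR>r}V\|$. For large $r\le R_*$ put $R=r^8$, $T=R^{3/2}$ and $\chi=\one_{r<\sR\le r^2}$. On the support of $\chi$, Lemma~\ref{lem:polymer}\,i) gives $Q_T1\lesssim R^2$. By~\eqref{eq:CS},
\[ \|\chi Q_T(\one_{\sR>R}V)\|\lesssim R\,e(R)\le r^8e(r^2). \]
In $\chi Q_T(\one_{\sR\le R}V)$, the part $|x-y|>a_RR$ of the kernel contributes $O(R^{-\infty})$, by the same lemma with $M=0$. By Cauchy--Schwarz and $\int K(y,x)\dd x=1$, the squared norm of the other part is at most a constant times
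\[ R^2\,\E\int_\T(\one_{\sR\le R}V^2)(y,u_T)\;\P\big(\chi(x,u_0)=1\text{ for some }|x-y|\le a_RR\;\big|\;u_T\big)\dd y . \]
Given $u_T$, the field $-u_0$ has the law of the Burgers evolution of $-u_T$. If $\chi=1$, then some scale in $[R^{1/8}/2,R^{1/4}]$ is not good. So the conditional probability is $O(R^{-\infty})$ by Lemma~\ref{lem:polymer}\,iii), whose proof is unaffected by the factor $1/2$. With~\eqref{eq:far} we obtain
\[ e(r)\le C\big(r^{-20}+r^8e(r^2)+r^8\lambda^{1/2}\big). \]
For $r\ge R_*$ we have $e(r)\le r^{-10}$ by the $L^4$ bound on $V$. Downward induction now gives $e(r)\le r^{-10}$ for all $r$ above an absolute constant.

\emph{Step 2: $V$ lives on a sparse set.} Let $r\le R_*$ and $T=r^{3/2}$. If $\sR(x)\le r$ and $x\notin\cS_r(h)$, then Lemma~\ref{lem:polymer}\,i) gives $Q_T1\lesssim a_r^7r^{-b}$. By \eqref{eq:CS}, \eqref{eq:far} and Step~1, $\|\one_{\cS_r^c}V\|\lesssim r^{-b/3}$. For dyadic $R\le R_*$ let $V'=\one_{\sR\le R}\one_{\cS_{R^{1/4}}}V$. Then
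\begin{equation}\label{eq:sparse}
 \|V-V'\|\lesssim R^{-b/12},\qquad|\{x\in I:V'(x,u)\neq0\}|\le R^{1-b/8}
\end{equation}
for all $u$ and all intervals $I$ of length $R$.

\emph{Step 3: proof of~\eqref{eq:nr}.} Let $\tilde k_r(x)=r^{-1}(1+|x|/r)^{-2}$. For $r\ge1$, Cauchy--Schwarz and~\eqref{eq:sparse} with $R=r\wedge R_*$ give $\|\tilde k_r*|V|\|\lesssim(r\wedge R_*)^{-b/16}$. For $r>R_*$ this suffices, since $\sup_xX_r\le\log N$ outside an event of negligible probability. For $r\le R_*$ we use~\eqref{eq:regular}, which gives
\[ X_r(x)\lesssim\big(\sR(y)\vee r\vee r^{-1}\big)^\kappa(1+|x-y|/r)^\kappa . \]
Hence $\mathsf n_r(g)\lesssim(r\vee r^{-1})^{2\kappa}\|\tilde k_r*(\sR^{2\kappa}|V|)\|$. For $r\le1$ we conclude by Step~1. For $r\ge1$ we split according to whether $\sR\le r$, and get $O(r^{4\kappa-b/16})$. The same bounds hold for $f$.

\emph{Step 4: proof of~\eqref{eq:separated}.} Take $R=R_*$ and $T=R^{3/2}$. If $\sR(x)\le R$ and $h^x$ is not a peak, then Lemma~\ref{lem:polymer}\,i) and~\eqref{eq:sparse} give
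\[ Q_T1\lesssim a_*^7R^{b/100},\qquad Q_T\one_{V'\ne0}\lesssim a_*^7R^{b/100-b/8}. \]
Apply~\eqref{eq:CS} to $V-V'$ and to $V'$. With~\eqref{eq:far} and Step~1, the part of $\nabla g$ where $h^x$ is not a peak has norm $O(R^{-b/20})$. By time reversal, the same holds for the part of $\nabla f$ where $-h^x$ is not a peak.

Suppose that $D(x,u)\le a_*$, and choose a peak $\varphi$ within distance $2a_*$ of $h^x$. Wiener measure is log-concave, so $p_R$ is log-concave by Pr\'ekopa's theorem. By~\eqref{eq:ballot},
\[ p_R(\varphi)\,p_R(-h^x)\le p_R\big(\tfrac12(\varphi-h^x)\big)^2\le p_R(0,2a_*)^2\lesssim a_*^{12}R^{-2}. \]
Since $36\kappa<b/50$, the function $-h^x$ is not a peak.
\end{proof}

Inserting~\eqref{eq:nr} in Lemma~\ref{lem:stream}, we obtain the following.

\begin{proposition}[Boltzmann--Gibbs principle]\label{prop:BG}
There is a constant $C$, depending only on $F$ and $\rho$, such that for every admissible $\lambda$, every $\lambda$-slow or $\lambda$-slow$^*$ function $g$, and all large $N$,
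\[ |\cB(v,g)|=|\cB(g,v)|\le C\eps^{1/4}\|\nabla v\|,\qquad v\in\mathcal H^1 . \]
\end{proposition}

\section{Comparison of the resolvents}

By~\eqref{eq:weak} and the core property, for tame $g$ and tame$^*$ $f$,
\begin{equation}\label{eq:green}
 \langle L^*v',g\rangle-\langle v',L_0g\rangle=\cB(v',g),\qquad\langle f,Lv\rangle-\langle L_0^*f,v\rangle=\cB(f,v)
\end{equation}
whenever $v'\in\dom L^*$ and $v\in\dom L$. Define $J_\lambda g=\cR_\lambda(\lambda-L_0)g$ and
\begin{equation}\label{eq:T}
 \cT_\lambda(f,g):=\langle(\lambda-L_0^*)f,\,J_\lambda g-g\rangle=\cB(f,J_\lambda g),
\end{equation}
where the equality is the second identity in~\eqref{eq:green}. In scattering theory $\cT_\lambda$ would be called the $T$-matrix. The first identity in~\eqref{eq:green} says that $J_\lambda g-g$ is the resolvent $\cR_\lambda$ applied to the functional $\cB(\cdot,g)$. So if $g$ is $\lambda$-slow, the energy estimate for $L$ and Proposition~\ref{prop:BG} give $\|\nabla J_\lambda g\|\lesssim1$. Consequently
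\begin{equation}\label{eq:eta}
 \eta:=\sup\,\limsup_{N\to\infty}|\cT_\lambda(f,g)|\lesssim\eps^{1/4},
\end{equation}
where the supremum runs over all sequences $N\to\infty$, admissible $\lambda$, $\lambda$-slow$^*$ $f$ and $\lambda$-slow $g$.

\subsection{Locality}

For an interval $I$, let $\E_I$ denote the conditional expectation given $u|_{I^c}$ and $\int_Iu$. It averages over the Brownian bridge in $I$.

\begin{lemma}\label{lem:Bismut}
Let $N^c\le\ell\le N/4$ for some $c>0$, let $I=[x-\ell,x+\ell]$, and let $\psi$ be bounded. For $s\le\ell^{\gamma/2}$,
\[ \int_x^{x+1}|\nabla_yP_s\psi|^2\dd y\lesssim(s\wedge1)^{-1}\Big(P_s\big[|\psi-\E_I\psi|^2\big]+O(N^{-\infty})\|\psi\|_\infty^2\Big). \]
For every $s>0$ the left hand side is $O((s\wedge1)^{-1}\|\psi\|^2_\infty)$. The constants may depend on $\eps$.
\end{lemma}

\begin{proof}
Only the Lipschitz constant of $F$ will enter, so we may assume that $F$ is smooth. Let $\delta_t$ solve the linearization $\partial_t\delta=\mathcal L_t\delta$ of~\eqref{eq:rescaled}, with $\delta_0$ of unit $L^2$ norm and supported in $[x,x+1]$. Let $\zeta(t,y)$ be a deterministic cutoff with $\zeta(0,\cdot)=1$. Suppose that $\varphi$ is unaffected by changes of the height within the support of $\zeta(s,\cdot)$. Shifting the noise in the adapted direction $(\partial_t-\mathcal L_t)(\zeta\delta)$ gives the Bismut formula (compare~\cite{EL})
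\[ \int_\T\delta_0\nabla P_s\varphi=-\E\Big[\varphi(u_s)\int_0^s\!\!\int_\T(\partial_t-\mathcal L_t)(\zeta\delta)\,\xi(\mathrm dt,\mathrm dy)\,\Big|\,u_0\Big]. \]
For $\varphi=\psi-\E_I\psi$ take $\zeta=\zeta_1(t):=(1-t/(s\wedge1))_+$. The stochastic integral has variance $O((s\wedge1)^{-1})$. The same choice with $\varphi=\psi$ gives the bound for all $s$.

For $\varphi=\E_I\psi$ take $\zeta=\zeta_0+(1-\zeta_0)\zeta_1$, where $\zeta_0(y)$ is smooth, supported inside $I$, and equal to one for $|y-x|\le\ell/2$. Then $(\partial_t-\mathcal L_t)(\zeta\delta)=(\partial_t\zeta)\delta+[\mathcal L_t,1-\zeta]\delta$. Both $\partial_t\zeta$ and $1-\zeta$ vanish for $|y-x|\le\ell/2$. By~\eqref{eq:speed} with the growing weight, the variance is $O((s\wedge1)^{-1}e^{Cs-(\ell/2)^\gamma})$.

We conclude by Cauchy--Schwarz, taking the supremum over $\delta_0$.
\end{proof}

\begin{proposition}\label{prop:local}
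For every admissible $\lambda$ there is an admissible $\Lambda\ge\lambda$ such that $\cT_\Lambda(f,g)\to0$ for all $\lambda$-slow$^*$ $f$ and $\lambda$-slow $g$.
\end{proposition}

\begin{proof}
Let $R_*$, $a_*$ and $D$ be associated with $\lambda$. Set $\ell=a_*^{1/10}$, $\Lambda=\ell^{-\gamma/4}$ and $v=J_\Lambda g$. Since $g$ is also $\Lambda$-slow, $\|\nabla v\|\lesssim1$. We first show that $\nabla v$ stays close to the peaks.

Fix $s\le\Lambda^{-2}=\ell^{\gamma/2}$ and consider the stationary solution of~\eqref{eq:rescaled}. Outside an event of negligible probability, $h_0$ and $h_s$ oscillate by at most $\ell^2$ on every interval of length $4\ell$, and $|h_s-h_0|\le\ell^2$ everywhere. The last bound follows from the mild formulation, stationarity and the linear growth of $F$. Note that $\ell^2=o(a_*)$.

Let $I=[x-\ell,x+\ell]$, and let $u^I$ be obtained by interpolating $h$ linearly on $I$. Put $\chi(u)=\one\{D(x,u^I)>a_*/2\}$, so that $\E_I\chi=\chi$. Off the negligible event, $D(x,u_0)>3a_*/4$ implies $\chi(u_s)=1$, and $\chi(u)=1$ implies $D(\cdot,u)>0$ on $I$. Lemma~\ref{lem:Bismut} and the Poincar\'e inequality for the Brownian bridge give, up to negligible terms,
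\[ (s\wedge1)\,\E\Big[\one_{D(x)>3a_*/4}\int_x^{x+1}|\nabla P_sg|^2\Big]\lesssim\E\big[\chi|g-\E_Ig|^2\big]\lesssim\ell^2\,\E\int_I\one_{D>0}|\nabla g|^2 . \]
We integrate over $x$ and use~\eqref{eq:separated} to get
\[ \|\one_{D>7a_*/8}\nabla P_sg\|\lesssim(s\wedge1)^{-1/2}\ell^{3/2}R_*^{-b/300}. \]
Now $v=\Lambda\int_0^\infty e^{-\Lambda s}P_sg\dd s-\cR_\Lambda L_0g$. Times $s>\Lambda^{-2}$ contribute a negligible amount to the gradient, and $\|\nabla\cR_\Lambda L_0g\|^2\le2\lambda/\Lambda$. Therefore
\begin{equation}\label{eq:vpeak}
 \|\one_{D>7a_*/8}\nabla v\|\lesssim\ell^{3/2}R_*^{-b/300}.
\end{equation}

We estimate $\cT_\Lambda(f,g)=\cB(f,v)$ by~\eqref{eq:stream}. By~\eqref{eq:nr}, the scales $r\notin[1/M,M]$ contribute $O(M^{-b/20})+o(1)$. So it suffices to show that the term with fixed $r$ tends to zero. There we may replace $1+X_r^2$ by $\log^3N$. The kernel $k_r*k_r$ is bounded and has mass $O(\ell^{-2})$ outside $[-\ell,\ell]$. It remains to bound
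\[ \E\iint_{|x-y|\le\ell}|\nabla_xf|\,|\nabla_yv|\dd x\dd y . \]
Off a negligible event, every such pair satisfies $D(x)\le a_*$ or $D(y)>7a_*/8$. By \eqref{eq:separated} and~\eqref{eq:vpeak}, the expression is $O(\ell^{5/2}R_*^{-b/300})$, which is a negative power of $N$.
\end{proof}

\subsection{The discrepancy vanishes}

\begin{proposition}\label{prop:square}
If $\eta\le1/10$, then $\eta\le5\eta^2$, and hence $\eta=0$.
\end{proposition}

\begin{proof}
Let $f$ be $\lambda$-slow$^*$, let $g$ be $\lambda$-slow, and take $\Lambda$ from Proposition~\ref{prop:local}. All triple norms below have index $\Lambda$. We rewrite $v=J_\lambda g$ at the rate $\Lambda$, by setting
\[ g'=\cR^0_\Lambda(\Lambda-L)v,\qquad e=g'-g,\qquad w=v-g'. \]
The resolvents are Markovian and $(\Lambda-L)v=(\Lambda-\lambda)v+(\lambda-L_0)g$. So $g'$ and $e$ are tame, $w$ is polynomially bounded, and
\begin{equation}\label{eq:LS}
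 J_\Lambda g'=v,\qquad(\lambda-L_0)e=(\Lambda-\lambda)w .
\end{equation}
By~\eqref{eq:T},
\begin{equation}\label{eq:split}
 \cT_\lambda(f,g)=\cB(f,v)=\cT_\Lambda(f,g)+\cT_\Lambda(f,e).
\end{equation}
We claim that $\tn e\le5\eta+o(1)$. Write $\eta'$ for a quantity $\eta+o(1)$. By homogeneity, all tame$^*$ $f_1$ and tame $g_1$ satisfy
\begin{equation}\label{eq:homog}
 |\cT_\Lambda(f_1,g_1)|\le\eta'\,(\tn{f_1}^*\vee N^{-1})(\tn{g_1}\vee N^{-1}).
\end{equation}
For polynomially bounded $\varphi$ let $f_\varphi=\Lambda(\cR^0_\Lambda)^*\varphi$. Then $L_0^*f_\varphi=\Lambda(f_\varphi-\varphi)$, so that
\[ \Lambda\langle\varphi,w\rangle=\cT_\Lambda(f_\varphi,g'),\qquad(\tn{f_\varphi}^*)^2=\Lambda\langle\varphi,\varphi-f_\varphi\rangle\le\Lambda\|\varphi\|^2 . \]
Put $M=\tn{g'}\vee1$. Taking $\varphi=w$ gives $\Lambda^{1/2}\|w\|\le\eta'M$. Since $L_0$ is dissipative, \eqref{eq:LS} then yields $\Lambda^{-1/2}\|L_0e\|\le\eta'M$. For $\varphi=e$ we use instead
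\[ (\tn{f_e}^*)^2=\langle-L_0e,f_e\rangle=\langle-L_0e,e\rangle+\langle L_0e,e-f_e\rangle\le\tn e^2+\tn e\,\tn{f_e}^*, \]
which shows that $\tn{f_e}^*\le2\tn e$. By \eqref{eq:LS} and~\eqref{eq:homog},
\[ \langle e,-L_0e\rangle\le\Lambda|\langle e,w\rangle|\le2\eta'M(\tn e\vee N^{-1}). \]
Adding the two bounds, we find $\tn e\le3\eta'M$. Since $M\le1+\tn e$ and $\eta\le1/10$, the claim follows.

In~\eqref{eq:split} the first term on the right tends to zero by Proposition~\ref{prop:local}. The second is at most $5\eta^2+o(1)$ by~\eqref{eq:homog}.
\end{proof}

\section{The invariance principle}\label{sec:invariance}

We now deduce the three theorems.

\paragraph{Small asymmetry} By~\eqref{eq:eta} and Proposition~\ref{prop:square}, there is $\eps_0>0$ such that $\eta=0$ for $\eps\le\eps_0$. Let $\varphi,\psi$ be polynomially bounded, and set $g=\lambda^{1/2}\cR^0_\lambda\psi$ and $f=\lambda^{1/2}(\cR_\lambda^0)^*\varphi$. Then $\tn g_\lambda\le2\|\psi\|$, $\tn f^*_\lambda\le2\|\varphi\|$, and
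\[ \cT_\lambda(f,g)=\lambda\langle\varphi,(\cR_\lambda-\cR^0_\lambda)\psi\rangle . \]
Choosing $\varphi=\lambda(\cR_\lambda-\cR_\lambda^0)\psi$ proves Theorem~\ref{thm:resolvent} for $\eps\le\eps_0$.

\paragraph{Arbitrary asymmetry} Return to the variables of~\eqref{eq:model}, and divide the generators by $\eps^{1/2}$. They become $\nu S+A$ and $\nu S+A_0$, where $\nu=\eps^{-1/2}$ and the operators $A,A_0$ do not depend on $\nu$. Write $\cR(\nu)$, $\cR^0(\nu)$ for their resolvents at $\lambda$. By the core property,
\[ \cR(\nu')-\cR(\nu)=\tfrac12(\nu-\nu')\,\cR(\nu')\nabla^*\nabla\cR(\nu). \]
The energy estimate gives $\|\nabla\cR(\nu)\nabla^*\|\le2/\nu$ and $\|\nabla\cR(\nu)\|^2\le2/(\nu\lambda)$, and the same for the adjoint. Let $\|\varphi\|,\|\psi\|\le1$. Iterating the identity, we see that $\lambda\langle\varphi,\cR(\nu)\psi\rangle$ is analytic in $\nu>0$, with $j$-th derivative bounded by $j!\,\nu^{-j}$. These bounds also hold for the Galerkin approximations of the Burgers equation, and hence for $\cR^0(\nu)$.

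Take any sequence $(N,\lambda,\psi)$ as in Theorem~\ref{thm:resolvent}, and any unit vectors $\varphi$. The functions $\nu\mapsto\lambda\langle\varphi,(\cR(\nu)-\cR^0(\nu))\psi\rangle$ are locally equicontinuous, and every limit point is real analytic on $(0,\infty)$. It vanishes for $\nu\ge\eps_0^{-1/2}$, and so it vanishes identically. This proves Theorem~\ref{thm:resolvent}.

\paragraph{Convergence} By \cite{QS,Vir,Wu}, the conclusion of Theorem~\ref{thm:main} holds for the stationary solution of the KPZ equation $\partial_th=\frac12\Delta h+\frac\beta2(\partial_xh)^2+\xi$, centered by its mean. Take $N=n^m$ with $m$ a large constant. By~\eqref{eq:speed} and (Z2), we may consider both equations on $\T$.

We first express heights through the slope $u$ in the moving frame. A test function on $\T$ is a constant plus a derivative. The centered spatial average of the height increment over a time $t\ge1$ has variance $O(t^2/N)$. For~\eqref{eq:model} this holds by stationarity, because $F(\rho*u)$ has integrable correlations. For the KPZ equation it follows from the It\^o trick~\cite{GJ,GP18}. Hence, up to errors that vanish in probability, the variables
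\[ \int(H^n(t,x)-H^n(0,x))\phi(x)\dd x\quad\text{and}\quad\int H^n(0,x)\phi'(x)\dd x,\qquad\phi\in C_c^\infty(\R), \]
are linear functionals of $u$ at the times $0$ and $n^{3/2}t$. Their joint characteristic functions have the form
\[ C_n(t_1,\dots,t_k)=\E\prod_{j=0}^k\varphi_j(u_{n^{3/2}t_j}),\qquad0=t_0\le t_1\le\dots\le t_k, \]
where the $\varphi_j$ depend on $n$ and $|\varphi_j|=1$.

The Laplace transform of $C_n$ in the gaps $t_j-t_{j-1}$ is the expectation of an alternating product of the $\varphi_j$ and of resolvents $n^{-3/2}\cR_{\lambda_jn^{-3/2}}$. By Theorem~\ref{thm:resolvent} we may replace the resolvents, one at a time, by those of $L_0$. So the Laplace transforms converge to those for the KPZ fixed point.

To remove the Laplace transform, let $\omega_n(t)=\|\varphi_j(u_{n^{3/2}t})-\varphi_j(u_0)\|_{L^2}$. By stationarity, $\omega_n(t)\le\omega_n(s)+\omega_n(s+t)$. Averaging over $s\le1/\lambda$ gives
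\[ \sup_{t\le1/\lambda}\omega_n(t)^2\lesssim\lambda\int_0^\infty e^{-\lambda s}\omega_n(s)^2\dd s . \]
By the case $k=1$, the right hand side converges as $n\to\infty$. Its limit tends to zero as $\lambda\to\infty$, because the fixed point is continuous in time. Thus the $C_n$ are asymptotically equicontinuous, and they converge pointwise. Finally, $H^n(t,\cdot)$ has Brownian increments for every $t$ and $n$, so local averages approximate point values uniformly in $n$. This proves Theorem~\ref{thm:main}.

\paragraph{Several components} We prove Theorem~\ref{thm:systems}. Now $L_0$ generates $d$ independent Burgers equations, with the velocities and couplings given by $c_1^\alpha$ and $c_2^\alpha$. After changing signs of components, all $c_2^\alpha$ are positive. By scaling, Lemma~\ref{lem:polymer} holds for each component in its own frame. Because $F$ is a gradient, $\mu$ is invariant and the matrix $G_s'$ is symmetric. So the Hessian terms in the derivation of~\eqref{eq:heat} still cancel, and Lemma~\ref{lem:stream} holds by the assumption on $F$. Lemmas \ref{lem:Q} and~\ref{lem:Bismut} are unchanged. Three points need an argument.

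\emph{Relative motion.} Let $\sR$ be the maximum of the regularity scales of the components. In Step~1 of Proposition~\ref{prop:gradient}, the frames separate by $O(\eps^{-1/2}T)$. This is at most $R^2$ if $r\ge1/\eps$ is large. Lemma~\ref{lem:polymer} only requires $R^3$-regularity, so Step~1 holds for such $r$, and~\eqref{eq:nr} holds for $r\ge\eps^{-4}$. For smaller $r$ we get $\mathsf n_r\lesssim\eps^{-2\kappa}(r\vee r^{-1})^{2\kappa}$. This still implies Proposition~\ref{prop:BG}.

\emph{Peaks of other components.} Let $D=\min_\alpha D^\alpha$, where $D^\alpha$ refers to component $\alpha$. To obtain~\eqref{eq:separated}, we must also bound $\one_{D^{\alpha'}\le a_*}\nabla^\alpha f$ for $\alpha'\ne\alpha$. Factor $(P_t^0)^*=P_t'P_t''$, where $P'_t$ acts on component $\alpha$ and $P_t''$ on the others. Let $T=R_*^{12}$. Since $P_t''$ is a contraction,
\[ \int_0^{2T}\|\nabla^\alpha P'_tf\|^2\dd t\le\|f\|^2-\|P'_{2T}f\|^2\le\|f\|^2-\|(P^0_{2T})^*f\|^2\lesssim T, \]
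where the last bound follows from the estimate preceding~\eqref{eq:far}. Choose $t\in[T,2T]$ such that $Y=\nabla^\alpha P_t'f$ has $\|Y\|\lesssim1$. By~\eqref{eq:far}, $\nabla^\alpha f=P_t''Y+O((T\lambda)^{1/2})$ in $L^2$. By Jensen's inequality, with $u_t$ evolving under $P''$,
\[ \|\one_{D^{\alpha'}\le a_*}P_t''Y\|^2\le\E\int_\T Y(x,u_t)^2\;\P\big(D^{\alpha'}(x,u_0)\le a_*\,\big|\,u_t\big)\dd x . \]
By Lemma~\ref{lem:Q} we may restrict to the event that $\sR(\cdot,u_t)\le R_*$ everywhere. Apply Lemma~\ref{lem:polymer}\,ii) with $R=t^{2/3}$ to the reversed evolution. The increment of $B^+-B^-$ over $[x-R_*,x+R_*]$ is nonnegative and has mean $4\theta_RR_*\le R_*^{-2}$. So with conditional probability $1-O(R_*^{-2})$, the profile of component $\alpha'$ is within distance $2$ of a Brownian motion $W$. In that case $D^{\alpha'}\le a_*$ forces $p_{R_*}(W,3a_*)\ge R_*^{-1+b/100}$. By~\eqref{eq:ballot} this has probability $O(a_*^6R_*^{-b/100})$. This proves~\eqref{eq:separated}, and Theorem~\ref{thm:resolvent} follows as before, in any common frame. In particular each component converges.

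\emph{Independence.} Observables of different components move at different speeds, so we need Theorem~\ref{thm:resolvent} with $\lambda+i\omega$ in place of $\lambda$ in the resolvents, uniformly in $\omega\in\R$. For this, replace $L$ and $L_0$ by $L-i\omega$ and $L_0-i\omega$ throughout, and take real parts in the energies. The semigroups only acquire the factor $e^{-i\omega t}$, which changes none of the estimates.

Let $\psi(t,u)$ be bounded, supported in a time interval of length $O(1/\lambda)$, and Lipschitz in $t$ with values in $L^2(\mu)$, with a constant polynomial in $N$. Plancherel's theorem in time gives
\begin{equation}\label{eq:retarded}
 \lambda\int_\R\Big\|\lambda\int_0^\infty e^{-\lambda t}(P_t-P^0_t)\psi(s+t)\dd t\Big\|^2\dd s\longrightarrow0 .
\end{equation}
Indeed, for $|\omega|\le N^C$ we apply the resolvent estimate to $\hat\psi(\omega)/(\|\hat\psi(\omega)\|\vee N^{-C})$, and for large $C$ the other frequencies are controlled by the Lipschitz bound.

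A joint characteristic function is the expectation of a product of factors $\varphi_j$ as above, each depending on one component in its own frame. By the estimate on $\omega_n$, applied to each component, it is asymptotically equicontinuous in all the times, including $t_0$. So we may integrate it against smooth bump functions of the distinct times, with disjoint ordered supports. Using~\eqref{eq:retarded} with $\lambda=n^{-3/2}$, we then replace $P$ by $P^0$, one time gap after the other, starting from the last. Under $P^0$ the components are independent. This proves Theorem~\ref{thm:systems}.

\end{document}
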